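\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Bi}{\mathcal B}
\newcommand{\Fi}{\mathcal F}
\newcommand{\Pc}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathrm d}
\newcommand{\ibf}{\mathbf i}
\newcommand{\wurz}{\varnothing}
\newcommand{\ov}{\overline}
\newcommand{\un}{\underline}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\argmax}{argmax}

\title{Endogeny and the validity of the cavity method}
\author{Claude}
\date{Autonomous unpublished manuscript}

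\begin{document}
\maketitle

\begin{abstract}\noindent
Aldous and Bandyopadhyay singled out endogeny of a recursive tree process
(RTP) as the key step in making the replica symmetric cavity method rigorous,
and Aldous proposed asymptotic essential uniqueness (AEU) of the optimum as a
mathematical counterpart of replica symmetry. We show that these notions
coincide. We consider optimization problems on sparse random hypergraphs with
a random field that has a positive density, under the concavity condition of
the interpolation method. This covers diluted spin glasses and weighted
Max-$k$-SAT and Max-$q$-Cut, at every edge density. We prove that five
properties are equivalent: the cavity equation has an endogenous solution, the
cavity formula for the optimal value is correct, AEU holds, there is no
disorder chaos, and the optimum can be computed locally. Without concavity,
AEU still implies the other four. To show that endogeny is necessary, we use
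the minimal solution of the higher-level equation of Mach, Sturm and Swart as a
trial state with broken replica symmetry. For two-valued spins, we deduce that
the de Almeida--Thouless condition is exact at zero temperature.
\end{abstract}

\tableofcontents
\newpage

\section{Random optimization problems}\label{S:model}

Let $A$ be a finite set of at least two \emph{spins}, let $k\geq2$ and
$\alpha>0$, and put $d:=\alpha k$. We write $\|\cdot\|$ for the supremum norm
and $\Pc(E)$ for the probability measures on a Polish space $E$. Let
$g:A\to\R$ and $\theta:A^k\to\R$ be random functions, called the \emph{field}
and the \emph{weight function}. Throughout, we assume that
$\E\|g\|^2+\E\|\theta\|^2<\infty$, that the law of $\theta$ is invariant under
permutations of its arguments, and that
\begin{equation}\label{field}
\mbox{the law of $g$, modulo additive constants, has an a.e.\ positive
density.}
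\end{equation}
Any field satisfies (\ref{field}) after adding independent Gaussian noise of
arbitrarily small variance.

An \emph{instance} of size $n$ has \emph{variables} $1,\ldots,n$, which carry
i.i.d.\ copies $g_v$ of $g$, and a Poisson$(\alpha n)$ number of
\emph{clauses}. Each clause $a$ independently receives a copy $\theta_a$ of
$\theta$ and $k$ independent uniform variables $v(a,1),\ldots,v(a,k)$. The
problem is to maximize
\begin{equation}\label{ham}
H_n(\sigma):=\sum_{v=1}^ng_v(\sigma_v)
+\sum_a\theta_a(\sigma_{v(a,1)},\ldots,\sigma_{v(a,k)})\qquad(\sigma\in A^n).
\end{equation}
Let $M_n$ be the maximum. By (\ref{field}), the maximizer $\sigma^*$ is a.s.\
unique. We let $\dist(\sigma,\sigma')$ denote the fraction of variables at
which $\sigma$ and $\sigma'$ differ.

The distance between two variables is the least number of clauses on a path
that joins them. The \emph{ball} $B_R(v)$ has as its \emph{interior} the
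variables at distance less than $R$ from $v$, and as its \emph{boundary} those
at distance $R$. It includes the fields of the interior variables and all
clauses that meet the interior, with their weight functions. Functions of a
ball are understood to depend only on its isomorphism class as a rooted
weighted hypergraph, and $|B_R(v)|$ is its number of variables.

There are three natural ways to say that the optimum is well behaved. Following
\cite{Ald01}, \emph{Asymptotic Essential Uniqueness} (AEU) means that all
nearly optimal configurations are close to the optimal one:
\begin{equation}\label{AEU}
\lim_{\eta\downarrow0}\limsup_{n\to\infty}
\E\max\big\{\dist(\sigma,\sigma^*):H_n(\sigma)\geq M_n-\eta n\big\}=0.
\end{equation}
Next, let $H^\eps_n$ be obtained from $H_n$ by resampling each field with
probability $\eps$, deleting each clause with probability $\eps$, and adding a
Poisson$(\eps\alpha n)$ number of new clauses. Let $\sigma^\eps$ be its
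maximizer. We call the optimum \emph{stable} if
\begin{equation}\label{stable}
\lim_{\eps\downarrow0}\limsup_{n\to\infty}\E\dist(\sigma^*,\sigma^\eps)=0.
\end{equation}
Failure of (\ref{stable}) is known as \emph{disorder chaos}. Finally, we call
the optimum \emph{local} if there are measurable functions $\tau_R$ such that
\begin{equation}\label{local}
\lim_{R\to\infty}\limsup_{n\to\infty}
\P\big[\sigma^*_1\neq\tau_R(B_R(1))\big]=0.
\end{equation}

Some of our results need the following concavity condition. It is the zero
temperature form of the hypothesis behind the interpolation method
\cite{FL03,PT04,Sal16}.
\begin{itemize}
\item[(C)] For all $\ell\geq1$ and $e\in\R^\ell$, the following function of
$\nu\in\Pc(A^\ell)$ is concave:
\begin{equation}\label{conc}
\E\int\max_{1\leq r\leq\ell}\big\{e_r+\theta(s^r_1,\ldots,s^r_k)\big\}\,
\nu(\di s_1)\cdots\nu(\di s_k).
\end{equation}
\end{itemize}
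Condition (C) involves neither $\alpha$ nor $g$. In Appendix~\ref{A:conc} we
check it for the diluted $k$-spin glass with even $k$, which for $k=2$ is the
Viana--Bray model. We also check it for problems that charge random penalties
for violated $k$-SAT clauses, for monochromatic edges, or for fully occupied
edges.

\section{The cavity RDE}

Let $\ov S:=\{x\in[-\infty,0]^A:\max x=0\}$ and $S:=\ov S\cap\R^A$. We identify
a spin $s$ with the element of $\ov S$ that is zero at $s$ and $-\infty$
elsewhere, and extend $\theta$ to $\ov S^k$ by
\begin{equation}\label{ext}
\theta[x_1,\ldots,x_k]:=\max_{s\in A^k}
\Big\{\theta(s_1,\ldots,s_k)+\sum_{j=1}^kx_j(s_j)\Big\}.
\end{equation}
This function is continuous and bounded in absolute value by $\|\theta\|$. Let
$\omega=(g,N,\theta_1,\ldots,\theta_N)$ consist of a field, a Poisson$(d)$
variable $N$, and $N$ weight functions, all chosen independently. Given inputs
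$x_{a,j}\in S$ $(1\leq a\leq N,\ 2\leq j\leq k)$, we call
$u_a:=\theta_a[\,\cdot\,,x_{a,2},\ldots,x_{a,k}]\in\R^A$ the \emph{message} of
the clause $a$, and set
\begin{equation}\label{gamma}
\zeta[\omega](x):=\max_{s\in A}\Big\{g(s)+\sum_{a=1}^Nu_a(s)\Big\},\qquad
\gamma[\omega](x):=g+\sum_{a=1}^Nu_a-\zeta[\omega](x)\in S.
\end{equation}
Let $T(\mu)$ be the law of $\gamma[\omega](X)$ when the inputs are i.i.d.\ with
law $\mu\in\Pc(S)$. The replica symmetric cavity equation at zero temperature
\cite{MP03} is the \emph{Recursive Distributional Equation} (RDE)
\begin{equation}\label{RDE}
T(\mu)=\mu.
\end{equation}
Solutions exist by the Schauder--Tychonoff theorem, since $T$ is continuous and
has tight range. Each of them inherits (\ref{field}). The cavity prediction for
$\lim_n\E M_n/n$ is
\begin{equation}\label{Bethe}
\Bi(\mu):=\E\,\zeta[\omega](X)-\alpha(k-1)\,\E\,\theta[X_1,\ldots,X_k],
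\end{equation}
where again all inputs are i.i.d.\ with law $\mu$.

Let $\T$ be the Galton--Watson tree with root $\wurz$ in which each variable
$\ibf$ carries an independent copy $\omega_\ibf$ of $\omega$. The variable
$\ibf$ has $N_\ibf$ clauses below it, each with $k-1$ new variables. It is
standard that $B_R(1)$ converges in total variation to $B_R(\wurz)$, that the
balls around two variables are asymptotically independent, and that each moment
of $|B_R(1)|$ is bounded in $n$. Let $\Fi_R$ $(R\leq\infty)$ be the
$\sigma$-field generated by the $\omega_\ibf$ at depth less than $R$.

Each solution $\mu$ of (\ref{RDE}) defines a \emph{Recursive Tree Process}
(RTP) in the sense of \cite{AB05}. This is a family $(X_\ibf)_{\ibf\in\T}$ in
which $X_\ibf$ is $\gamma[\omega_\ibf]$ applied to the values at the children
of $\ibf$, and in which, given $\Fi_R$, the values at depth $R$ are i.i.d.\
with law $\mu$. We call $\mu$ \emph{endogenous} if $X_\wurz$ is a.s.\ equal to
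an $\Fi_\infty$-measurable random variable.

Let $\tau^\mu_R(B_R(\wurz))$ be a most likely value of $\argmax X_\wurz$ given
$\Fi_R$, with ties broken by a fixed rule, and give $\tau^\mu_R$ a fixed value
on balls that are not trees. If $\mu$ is endogenous, then by martingale
convergence
\begin{equation}\label{tauconv}
\tau^\mu_R(B_R(\wurz))\longrightarrow\argmax X_\wurz\quad\mbox{a.s.}
\qquad(R\to\infty).
\end{equation}
We also write $\tau^\mu_R$ for the configuration
$(\tau^\mu_R(B_R(v)))_{v\leq n}$.

Aldous and Bandyopadhyay \cite[Section~7]{AB05} describe a general scheme for
proving cavity predictions, in which endogeny serves to transfer a solution
from the tree to the finite problem. The scheme leaves open whether endogeny is
only a convenient hypothesis, or whether the prediction is false without it.
The connection between AEU and replica symmetry goes back to \cite{Ald01}.
Aldous and Percus \cite{AP03} argue that replica symmetry breaking rules out
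AEU, and caution that the converse need not hold. We refer to
Appendix~\ref{A:earlier} for more on earlier work.

\section{Endogeny and replica symmetry}

Our main result settles both questions for the problems of
Section~\ref{S:model}.

\begin{theorem}[Endogeny and replica symmetry]\label{T:main}
Assume {\rm(C)}. Then the following statements are equivalent.
\begin{enumerate}
\item The RDE (\ref{RDE}) has an endogenous solution.
\item $\E M_n/n\to\Bi(\mu)$ for some solution $\mu$ of the RDE (\ref{RDE}).
\item AEU holds.
\item The optimum is stable.
\item The optimum is local.
\end{enumerate}
If they hold, then the solutions in {\rm(i)} and {\rm(ii)} are unique and
equal, and (\ref{local}) holds with $\tau_R=\tau^\mu_R$. In all cases, every
nonendogenous solution $\mu$ satisfies $\sup_n\E M_n/n<\Bi(\mu)$.
\end{theorem}

By \cite[Thm~1]{MSS18}, endogeny is equivalent to bivariate uniqueness, so
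(ii)--(v) are decided by a fixed point equation for two copies of the RTP. When
they hold, one finds all but a small fraction of the optimal spins by iterating
(\ref{gamma}) a bounded number of times, starting from i.i.d.\ values with law
$\mu$. When they fail, the proof shows that they fail along every subsequence.

A large part of Theorem~\ref{T:main} holds for arbitrary weight functions.

\begin{theorem}[General weight functions]\label{T:gen}
Without assuming {\rm(C)}, one has
{\rm(iii)}$\Rightarrow${\rm(v)}$\Rightarrow${\rm(iv)}. If {\rm(iv)} holds, then
endogenous solutions exist and
\begin{equation}\label{maxform}
\lim_{n\to\infty}\E M_n/n
=\max\big\{\Bi(\mu):\mu\mbox{ is an endogenous solution of (\ref{RDE})}\big\}.
\end{equation}
If {\rm(iii)} holds, then the maximum is attained at a single $\mu$, and
(\ref{local}) holds with $\tau_R=\tau^\mu_R$.
\end{theorem}

Assumption (\ref{field}) cannot simply be dropped from Theorem~\ref{T:main}.
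For Max-$k$-SAT with $g=0$, the point mass at $0\in S$ is an endogenous
solution for every $\alpha$. It predicts that almost all clauses can be
satisfied, which is false for large $\alpha$. We make no claims about hard
constraints, prescribed degrees, or positive temperature.

\section{The linearized RDE}

For two-valued spins, condition (i) can be made explicit. Let $A=\{-1,1\}$ and
assume that $\|\theta\|\leq L/2$ a.s.\ for a constant $L>0$. We identify a
vector $x\in\R^A$, modulo constants, with the number $x(1)-x(-1)$. Then $S$
becomes $\R$ and messages lie in $[-L,L]$. Let $\mu$ solve (\ref{RDE}), let
$X_2,\ldots,X_k$ be i.i.d.\ with law $\mu$, and let $F(s)$ be the message of a
clause with inputs $X_2+s,X_3,\ldots,X_k$. By (\ref{ext}),
\begin{equation}\label{kinks}
F(s)=c+(X_2+s-c_1)^+-(X_2+s-c_2)^+,
\end{equation}
where $c,c_1,c_2$ are continuous functions of $\theta,X_3,\ldots,X_k$. Thus $F$
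is monotone, and its derivative $\dot F$ equals $\pm1$ on an interval, possibly
empty, and zero elsewhere. Let $\lambda(\mu)$ be the spectral radius of the
operator on $C[-L,L]$ given by
\begin{equation}\label{Kdef}
K\phi(s):=d(k-1)\,\E\big[|\dot F(s)|\,\phi(F(s))\big].
\end{equation}
This operator describes how an infinitesimal perturbation travels through the
tree. The condition $\lambda(\mu)\leq1$ is the zero temperature form of the
stability condition of de Almeida and Thouless \cite{AT78}; compare
\cite{PRR14}.

\begin{theorem}[The de Almeida--Thouless condition]\label{T:AT}
In the setting of this section, a solution $\mu$ of (\ref{RDE}) is endogenous
if and only if $\lambda(\mu)\leq1$. Hence, under {\rm(C)}, one has
$\E M_n/n\to\Bi(\mu)$ if and only if $\lambda(\mu)\leq1$.
\end{theorem}

In particular, under (C), replica symmetry cannot break while the cavity
solution is linearly stable. The next result shows that both alternatives of
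Theorem~\ref{T:main} occur. It locates the transition up to a bounded error in
the standard deviation of the field.

\begin{corollary}[The spin glass in a Gaussian field]\label{C:VB}
Let $k=2$, $\theta(s_1,s_2)=\frac12Js_1s_2$ and $g(s)=\frac12hs$, where $J$ is
a uniform sign and $h$ is a centered Gaussian with variance $v>0$. Then
statements {\rm(i)--(v)} of Theorem~\ref{T:main} all hold if $v\geq2d^2/\pi$,
and they all fail if $v<2d^2/\pi-d-1$.
\end{corollary}

\section{The higher-level RDE}

In this section we state the four propositions from which
Theorems~\ref{T:main} and \ref{T:gen} follow. The first concerns the
higher-level RDE of \cite{MSS18}. Let $\mu$ solve (\ref{RDE}), let $\un\mu$ be
the law of $\xi:=\P[X_\wurz\in\cdot\,|\Fi_\infty]$, and let $\ov\mu$ be the law
of $\delta_{X_\wurz}$. These are the minimal and maximal solutions of the
higher-level RDE with mean $\mu$. Their second moment measures are
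\begin{equation}
\un\mu^{(2)}=\E[\xi\otimes\xi]\quad\mbox{and}\quad
\ov\mu^{(2)}=\P\big[(X_\wurz,X_\wurz)\in\cdot\,\big].
\end{equation}
For $\nu\in\Pc(S^2)$, let $T^{(2)}(\nu)$ be the law of
$(\gamma[\omega](X),\gamma[\omega](X'))$ when the input pairs are i.i.d.\ with
law $\nu$. We need the following facts from \cite[Sections~4 and 5]{MSS18}:
both $\un\mu^{(2)}$ and $\ov\mu^{(2)}$ are fixed points of $T^{(2)}$, and they
are equal if and only if $\mu$ is endogenous.

For $\rho\in\Pc(\Pc(S))$, attach to each input an independent random measure
with law $\rho$. Let $\langle\,\cdot\,\rangle$ denote the average over inputs
drawn independently from these measures, with $\omega$ and $\theta$ fixed. The
functional of M\'ezard and Parisi with one step of replica symmetry breaking is
\begin{equation}\label{By}
\Bi_y(\rho):=\frac1y\,\E\log\big\langle e^{y\zeta[\omega](x)}\big\rangle
-\frac{\alpha(k-1)}y\,\E\log\big\langle e^{y\theta[x_1,\ldots,x_k]}\big\rangle
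\qquad(y>0).
\end{equation}
Note that $\Bi_y(\ov\mu)=\Bi(\mu)$. Under (C), the method of \cite{FL03,PT04}
gives
\begin{equation}\label{upper}
\E M_n/n\leq\Bi_y(\rho)\qquad\big(n\geq1,\ y>0,\ \rho\in\Pc(\Pc(S))\big),
\end{equation}
as we show in Appendix~\ref{A:conc}. So the maximal solution $\ov\mu$ yields
the cavity prediction as an upper bound. The minimal solution does strictly
better whenever it is different.

\begin{proposition}[The minimal solution as a trial state]\label{P:strict}
If $\mu$ is a nonendogenous solution of (\ref{RDE}), then
$\Bi_y(\un\mu)<\Bi(\mu)$ for all small $y>0$.
\end{proposition}

For endogenous solutions, the prediction is attained by a local rule.

\begin{proposition}[Local configurations]\label{P:lower}
If $\mu$ is an endogenous solution of (\ref{RDE}), then
$\lim_{R\to\infty}\lim_{n\to\infty}\E H_n(\tau^\mu_R)/n=\Bi(\mu)$.
\end{proposition}

To exclude other nearly optimal configurations, we reward disagreement with
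$\tau^\mu_R$ on a sparse random set of variables. After revealing the balls
around this set, the interpolation method still applies to the remaining
clauses, and it is exact to first order in the density of the set.

\begin{proposition}[Essential uniqueness]\label{P:AEU}
If {\rm(C)} holds and (\ref{RDE}) has an endogenous solution, then AEU holds.
\end{proposition}

The last proposition constructs endogenous solutions from finite instances.
For a function $H$ on configurations, define the \emph{max-marginal}
$x_v(H)\in S$ by
\begin{equation}
x_v(H)(s):=\max\{H(\sigma):\sigma_v=s\}-\max H.
\end{equation}
Since $\|x_v(H_n)\|\leq2\|g_v\|+2\sum_{a\ni v}\|\theta_a\|$, the random
measures $\mu_n:=\frac1n\sum_v\delta_{x_v(H_n)}$ form a tight sequence.

\begin{proposition}[Stability implies endogeny]\label{P:stab}
Assume that along some subsequence, (\ref{stable}) holds and $\mu_n$ converges
in law to a random measure $\mu$. Then $\mu$ is a.s.\ an endogenous solution of
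(\ref{RDE}), and $\E M_n/n\to\E\,\Bi(\mu)$ along this subsequence.
\end{proposition}

\section{Proof of the main theorem}

In this section we take Propositions~\ref{P:strict}--\ref{P:stab} and formula
(\ref{upper}) for granted. The following lemma explains the role of
(\ref{field}): it allows us to recover max-marginals from optimal spins.

\begin{lemma}[Spins determine max-marginals]\label{L:spin}
Let $(Y_m,Y'_m)_{m\geq1}$ be a tight sequence of $S^2$-valued random variables,
independent of $g$. If $\P[\argmax(g+Y_m)\neq\argmax(g+Y'_m)]\to0$, then
$Y_m-Y'_m\to0$ in probability.
\end{lemma}

\begin{proof}
Put $\varphi(y,y'):=\P[\argmax(g+y)\neq\argmax(g+y')]$. Maximizers are a.s.\
unique, so $\varphi$ is continuous on $S^2$. If $y\neq y'$, then there are
spins $s,t$ with $y(s)-y(t)>y'(s)-y'(t)$. For $g$ in a nonempty open set, $g+y$
is then maximal at $s$ and $g+y'$ at $t$, so $\varphi(y,y')>0$ by
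(\ref{field}). Thus $\varphi$ is bounded away from zero on each compact set
that avoids the diagonal, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:gen}]
We have $H_n(\sigma^\eps)\geq M_n-2\|H_n-H^\eps_n\|$ and
$\E\|H_n-H^\eps_n\|=O(\eps n)$, so (iii)$\Rightarrow$(iv) by Markov's
inequality. For fixed $R$, resampling changes $B_R(1)$ with probability
$O(\eps)$, so (v)$\Rightarrow$(iv).

Assume (iv) and let $\Bi^*$ be the supremum of $\Bi$ over the endogenous
solutions. Proposition~\ref{P:lower} gives $\liminf_n\E M_n/n\geq\Bi^*$. Choose
a subsequence along which $\E M_n/n$ tends to its limit superior and $\mu_n$
converges in law to some $\mu$. By Proposition~\ref{P:stab}, $\mu$ is a.s.\ an
endogenous solution and $\limsup_n\E M_n/n=\E\,\Bi(\mu)\leq\Bi^*$. Hence the
limit exists and $\Bi(\mu)=\Bi^*$ a.s., which proves (\ref{maxform}).

Now assume (iii) and let $\mu$ be any maximizer in (\ref{maxform}). By
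Proposition~\ref{P:lower}, the nonnegative random variable
$(M_n-H_n(\tau^\mu_R))/n$ has a mean that tends to zero as $n\to\infty$ and
then $R\to\infty$. So AEU gives (\ref{local}) with $\tau_R=\tau^\mu_R$, and (v)
holds. Let $\mu'$ be another maximizer, and realize both RTPs as functions of
the same tree. Both $\tau^\mu_R$ and $\tau^{\mu'}_R$ approximate $\sigma^*$, so
(\ref{tauconv}) gives $\argmax X_\wurz=\argmax X'_\wurz$ a.s. Modulo constants,
$X_\wurz=g_\wurz+Y$ and $X'_\wurz=g_\wurz+Y'$ with $(Y,Y')\in S^2$ independent
of $g_\wurz$. Lemma~\ref{L:spin}, applied to a constant sequence, yields $Y=Y'$
a.s., and hence $\mu=\mu'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
If $\mu$ is endogenous, then $\E M_n/n\to\Bi(\mu)$ by
Proposition~\ref{P:lower} and (\ref{upper}) with $\rho=\ov\mu$. If it is not,
then $\sup_n\E M_n/n<\Bi(\mu)$ by Proposition~\ref{P:strict} and (\ref{upper})
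with $\rho=\un\mu$. So (i)$\Leftrightarrow$(ii), with the same solutions.
Proposition~\ref{P:AEU} gives (i)$\Rightarrow$(iii), and Theorem~\ref{T:gen}
gives (iii)$\Rightarrow$(v)$\Rightarrow$(iv)$\Rightarrow$(i). Every endogenous
solution attains the maximum in (\ref{maxform}), so the last part of
Theorem~\ref{T:gen} yields the remaining claims.
\end{proof}

\section{Other proofs}

It remains to prove Propositions~\ref{P:strict}--\ref{P:stab},
Theorem~\ref{T:AT} and Corollary~\ref{C:VB}. We use two standard tools.

The first is \emph{Mecke's formula}. For a Poisson number of i.i.d.\ items, the
expectation of a sum over the items equals their mean number times the
expected contribution of one added item. We combine it with the observation
that adding to $\omega$ a clause with weight function $\theta$ and inputs
$x_2,\ldots,x_k$ increases $\zeta[\omega](x)$ by
\begin{equation}\label{add}
\theta\big[\gamma[\omega](x),x_2,\ldots,x_k\big].
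\end{equation}

The second is the \emph{Hoeffding decomposition} $G=\sum_IG_I$ of a square
integrable function of finitely many independent coordinates into orthogonal
components, indexed by sets $I$ of coordinates. The component $G_I$ vanishes if
$G$ does not depend on some coordinate in $I$. If $G'$ is computed after
keeping each coordinate with probability $t$ and resampling it otherwise, then
$\E[GG']=\sum_It^{|I|}\|G_I\|_2^2$.

\subsection{Nonendogenous solutions}

\begin{proof}[Proof of Proposition~\ref{P:strict}]
Put $\kappa:=\ov\mu^{(2)}-\un\mu^{(2)}$ and $\nu_t:=\un\mu^{(2)}+t\kappa$ for
$0\leq t\leq1$. With i.i.d.\ input pairs of law $\nu_t$, define
\begin{equation}
Q(t):=\E\big[\zeta[\omega](X)\,\zeta[\omega](X')\big]
-\alpha(k-1)\,\E\big[\theta[X_1,\ldots,X_k]\,\theta[X'_1,\ldots,X'_k]\big].
\end{equation}
If $Z$ takes values in an interval of length $D$, then
$y^{-2}\log\langle e^{y(Z-\langle Z\rangle)}\rangle$ lies in $[0,D^2/8]$ and
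tends to half the variance of $Z$ as $y\downarrow0$. For $Z=\zeta[\omega](x)$
we can take $D=2\sum_a\|\theta_a\|$, and for $Z=\theta[x_1,\ldots,x_k]$ we can
take $D=2\|\theta\|$. By dominated convergence,
\begin{equation}
\Bi_y(\un\mu)=\Bi(\mu)+\tfrac12y\big(Q(1)-Q(0)\big)+o(y).
\end{equation}
It therefore suffices to show that $\dot Q(t)<0$ for $0<t<1$.

\emph{Step 1: the derivative.} For finite signed measures $m_1,\ldots,m_k$ on
$S^2$, let
\[
\Gamma(m_1,\ldots,m_k):=\E\int\theta[x_1,\ldots,x_k]\,\theta[x'_1,\ldots,x'_k]
\prod_{j=1}^km_j(\di x_j,\di x'_j).
\]
To differentiate $Q$, we replace $\nu_t$ by $\kappa$ at one input and sum over
the inputs. Our moment assumptions justify doing this term by term in $N$. By
Mecke's formula and (\ref{add}), the first term of $Q$ has derivative
\[
d(k-1)\,\E\int\big(\zeta+\theta[Y,x_2,\ldots,x_k]\big)
\big(\zeta'+\theta[Y',x'_2,\ldots,x'_k]\big)\,
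\kappa(\di x_2,\di x'_2)\prod_{j=3}^k\nu_t(\di x_j,\di x'_j).
\]
Here $(\zeta,Y)$ and $(\zeta',Y')$ are the values of (\ref{gamma}) without the
added clause, so $(Y,Y')$ has law $T^{(2)}(\nu_t)$. Both marginals of $\kappa$
vanish, so all terms that contain $\zeta$ or $\zeta'$ integrate to zero. The
second term of $Q$ has derivative
$-\alpha(k-1)k\,\Gamma(\nu_t,\kappa,\nu_t,\ldots,\nu_t)$. Hence
\begin{equation}\label{dQ}
\dot Q(t)=-d(k-1)\,\Gamma(\Delta_t,\kappa,\nu_t,\ldots,\nu_t)
\quad\mbox{with}\quad\Delta_t:=\nu_t-T^{(2)}(\nu_t).
\end{equation}

\emph{Step 2: the sign.} Let $f:S\to\R$ be bounded and measurable. Attach to
the inputs i.i.d.\ measures $\xi_{a,j}$ with law $\un\mu$. Decompose
$G:=f\circ\gamma[\omega]$ with respect to their product, and put
$c_m(f):=\E\sum_{|I|=m}\|G_I\|_2^2$. A pair with law $\nu_t$ is obtained by
sampling from $\xi_{a,j}$ and then resampling with probability $1-t$, so
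\[
\int f\otimes f\,\di T^{(2)}(\nu_t)=\sum_{m\geq0}c_m(f)\,t^m.
\]
The function $t\mapsto\int f\otimes f\,\di\nu_t$ is affine. It agrees with this
series at $t=0$ and $t=1$, because $\nu_0$ and $\nu_1$ are fixed points of
$T^{(2)}$. Therefore
\begin{equation}\label{posdef}
\int f\otimes f\,\di\Delta_t=\sum_{m\geq2}c_m(f)(t-t^m)\geq0.
\end{equation}
Next, observe that
\[
\kappa=\tfrac12\int(\delta_x-\delta_{x'})^{\otimes2}\,
\un\mu^{(2)}(\di x,\di x'),\qquad
\nu_t=(1-t)\,\E[\xi^{\otimes2}]+t\int\delta_x^{\otimes2}\,\mu(\di x).
\]
Inserting this writes $\Gamma(\Delta_t,\kappa,\nu_t,\ldots,\nu_t)$ as a mixture
of expressions of the form (\ref{posdef}). We keep only the diagonal part of
each factor $\nu_t$. Let $\Lambda$ be the joint law of the messages
\[
u=\theta[\,\cdot\,,X_2,X_3,\ldots,X_k]\quad\mbox{and}\quad
u'=\theta[\,\cdot\,,X'_2,X_3,\ldots,X_k],
\]
where $(X_2,X'_2)$ has law $\un\mu^{(2)}$ and $X_3,\ldots,X_k$ are independent
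with law $\mu$. Put $f_{u,u'}(x):=\max(x+u)-\max(x+u')$, which does not change
if a constant is added to $x$. Then
\begin{equation}\label{Glow}
\Gamma(\Delta_t,\kappa,\nu_t,\ldots,\nu_t)\geq\tfrac12t^{k-2}
\int\sum_{m\geq2}c_m(f_{u,u'})(t-t^m)\,\Lambda(\di u,\di u')\geq0.
\end{equation}

\emph{Step 3: strictness.} Suppose that the integral in (\ref{Glow}) vanishes
for some $0<t<1$. For $\Lambda$-a.e.\ $(u,u')$ and $f=f_{u,u'}$, the function
$f\circ\gamma[\omega]$ then a.s.\ has no Hoeffding components of order two or
more, so its mixed second differences vanish. We apply this on the event $N=2$,
to one input of each clause. This shows that
\[
f(g+u_1+u_2)-f(g+u_1+u'_2)-f(g+u'_1+u_2)+f(g+u'_1+u'_2)=0
\]
for a.e.\ $g$ and $\Lambda^{\otimes3}$-a.e.\ $(u,u'),(u_1,u'_1),(u_2,u'_2)$. By
continuity and (\ref{field}), the identity holds for all $g\in\R^A$ and all
triples in the support of $\Lambda$.

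Take the three pairs equal, put $w:=u-u'$, and choose $g=jw-3u'$ with
$j\in\mathbb Z$. The identity says that all third differences of
$j\mapsto\max(jw)$ vanish, so this function is a polynomial on $\mathbb Z$. It
equals $j\max w$ for $j\geq0$ and $j\min w$ for $j\leq0$. Hence $w$ is
constant.

Now take i.i.d.\ input pairs $(X_{a,j},X'_{a,j})$ with law $\un\mu^{(2)}$ and
change the inputs from $X$ to $X'$ one at a time. Each step a.s.\ alters one
message by a constant, so $\gamma[\omega](X)=\gamma[\omega](X')$ a.s. Thus
$\un\mu^{(2)}=T^{(2)}(\un\mu^{(2)})$ is concentrated on the diagonal and $\mu$
is endogenous, contrary to our assumption.
\end{proof}

\subsection{Endogenous solutions}

Let $\mu$ solve (\ref{RDE}). We abbreviate $\E\zeta:=\E\,\zeta[\omega](X)$ and
$b:=\E\,\theta[X_1,\ldots,X_k]$. The \emph{star problem} is to maximize
\begin{equation}\label{star}
g(\sigma_0)+\sum_{a=1}^N\Big(\theta_a(\sigma_0,\sigma_{a,2},\ldots,\sigma_{a,k})
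+\sum_{j=2}^kX_{a,j}(\sigma_{a,j})\Big),
\end{equation}
where the $X_{a,j}$ are i.i.d.\ with law $\mu$. Since $g$ and $\mu$ have
densities modulo constants, its maximizer $\tau$ is a.s.\ unique.

\begin{lemma}[The star problem]\label{L:star}
One has $\E\big[g(\tau_0)+\frac1k\sum_{a=1}^N\theta_a(\tau)\big]=\Bi(\mu)$.
\end{lemma}

\begin{proof}
We have $g(\tau_0)=\zeta[\omega](X)-\sum_au_a(\tau_0)$. Apply Mecke's formula
to both sums over $a$. Since $T(\mu)=\mu$, the rest of the star supplies the
added clause with a first input $X_1$ of law $\mu$. On this clause, $\tau$ is
the maximizer $(\tau_1,\ldots,\tau_k)$ in (\ref{ext}) for i.i.d.\ inputs
$X_1,\ldots,X_k$. With $c:=\E X_1(\tau_1)$, its message satisfies
$\E u(\tau_1)=b-c$, and $\E\theta(\tau)=b-kc$. The total is
$\E\zeta-d(b-c)+\alpha(b-kc)=\Bi(\mu)$.
\end{proof}

We use this together with the following consequence of symmetry. If a
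configuration $\sigma$ is chosen by a rule that commutes with relabeling the
variables, then
\begin{equation}\label{pervar}
\frac1n\,\E H_n(\sigma)
=\E\Big[g_1(\sigma_1)+\frac1k\sum_{(a,j):\,v(a,j)=1}\theta_a(\sigma)\Big].
\end{equation}
The integrand on the right is bounded in $L^2$, uniformly in $n$ and the rule.

\begin{proof}[Proof of Proposition~\ref{P:lower}]
Write $X_\wurz=\mathsf X(\T)$. For a variable $w$ of $B_1(\wurz)$, let $\T^w$
be the tree rerooted at $w$. By Mecke's formula, deleting a clause at the root,
or rerooting at one of its variables, gives a tree whose law is absolutely
continuous with respect to that of $\T$. So for these trees too, $\mathsf X$
a.s.\ satisfies the recursion (\ref{gamma}) at the root, and (\ref{tauconv})
holds.

Consider the star problem whose inputs are the values of the RTP at depth one.
At most two applications of the recursion show that $\mathsf X(\T^w)$ is its
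max-marginal at $w$. Hence $(\tau^\mu_R(B_R(w)))_{w\in B_1(\wurz)}$ converges
a.s.\ to its maximizer as $R\to\infty$. Now apply (\ref{pervar}) to
$\sigma=\tau^\mu_R$, let $n\to\infty$ and then $R\to\infty$, and use
Lemma~\ref{L:star}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:AEU}]
Let $\mu$ be endogenous. By Proposition~\ref{P:lower} and (\ref{upper}), we
know that $\E M_n/n\to\Bi(\mu)$. Fix $R\geq1$ and $0<\beta<1$, and let
\[
\delta(R,\beta):=\P\big[X_\wurz(s)>-\beta
\mbox{ for some }s\neq\tau^\mu_R(B_R(\wurz))\big].
\]
By (\ref{tauconv}) and the uniqueness of $\argmax X_\wurz$, this tends to zero
as $R\to\infty$ and then $\beta\downarrow0$. Let $U$ contain each variable
independently with probability $\eps$, and put
\[
H^+(\sigma):=H_n(\sigma)
+\beta\sum_{v\in U}1\big\{\sigma_v\neq\tau^\mu_R(B_R(v))\big\}.
\]
We claim that
\begin{equation}\label{bonus}
\limsup_{n\to\infty}\frac1n\,\E\max H^+
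\leq\Bi(\mu)+\eps\beta\,\delta(R,\beta)+O(\eps^{3/2}).
\end{equation}
Here and below, implied constants may depend on $R$, but not on $\eps$ or $n$.

We first show that (\ref{bonus}) implies AEU. Let $\sigma$ be any function of
the instance such that $H_n(\sigma)\geq M_n-\eta n$. Since $U$ is independent
of the instance,
\[
\frac1n\,\E\max H^+\geq\frac1n\,\E M_n-\eta
+\eps\beta\,\E\dist(\sigma,\tau^\mu_R).
\]
We use this for $\sigma^*$, and for the $\sigma$ that is furthest from
$\sigma^*$ among those allowed. By (\ref{bonus}) and the triangle inequality,
the limit superior in (\ref{AEU}) is at most
$2\delta(R,\beta)+2(\eta+O(\eps^{3/2}))/(\eps\beta)$. Letting
$\eta\downarrow0$, $\eps\downarrow0$, $R\to\infty$ and $\beta\downarrow0$, in
this order, gives (\ref{AEU}). It remains to prove (\ref{bonus}).

\emph{Step 1: interpolation outside the balls.} Let $V_1$ be the set of
variables in the balls $B_R(v)$ with $v\in U$, let $V_0$ be the union of their
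interiors, and put $p_i:=|V_i|/n$. We condition on $U$, on $V_0$ and its
fields, and on all clauses that meet $V_0$, and write $\E'$ for the conditional
expectation. This information determines the extra term in $H^+$. The event
$\{V_0=V\}$ depends only on $U$ and the clauses that meet $V$. So the remaining
clauses form a Poisson process on the complement of $V_0$, with mean number
$m=\alpha n(1-p_0)^k$.

Apply Lemma~\ref{L:interp} of Appendix~\ref{A:conc} to these clauses, with a
single index $i$ and inputs of law $\mu$. This gives
\begin{equation}\label{step1}
\E'\max H^+\leq\E'\max H^{(d')}-(k-1)mb,\qquad d':=d(1-p_0)^{k-1}.
\end{equation}
Here $H^{(r)}$ is obtained from $H^+$ by removing the remaining clauses and
giving each variable outside $V_0$ a Poisson$(r)$ number of independent
messages $\theta[\,\cdot\,,X_2,\ldots,X_k]$.

In $H^{(r)}$, the variables outside $V_1$ are isolated. Let $z(r)$ be the
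expected contribution of one of them to the maximum. Then $z(d)=\E\zeta$ and
$|z''|\leq2\E\|\theta\|$. Moreover $z'(d)=b$, by (\ref{add}) and $T(\mu)=\mu$.
Hence
\begin{align*}
z(d')&=\E\zeta-d(k-1)p_0b+O(p_0^2),\\
(k-1)mb/n&=\alpha(k-1)b-d(k-1)p_0b+O(p_0^2).
\end{align*}
Let $W$ be the maximum of the part of $H^{(d)}$ that lives on $V_1$. Raising
the rate from $d'$ to $d$ on $V_1\setminus V_0$ changes the expected maximum by
$O(np_0p_1)$. The terms that are linear in $p_0$ cancel in (\ref{step1}), and
we obtain
\begin{equation}\label{step2}
\E'\max H^+\leq n\Bi(\mu)+\E'W-|V_1|\,\E\zeta+O(np_1^2).
\end{equation}
Since $p_1\leq\frac1n\sum_{v\in U}|B_R(v)|$, we have
$\E p_1^2=O(\eps^2+\eps/n)$.

\emph{Step 2: the balls.} Call $v\in U$ \emph{good} if $B_R(v)$ is a tree and
shares no variable with the ball around another point of $U$. Given that
$v\in U$, it is bad with probability at most
$\eps\,\E|B_{2R}(1)|+o(1)$. The quantity $\E'W-|V_1|\,\E\zeta$ is the sum of
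one term for each good ball and a remainder. Let $Z_v$ be $|B_R(v)|$ plus the
sum of the norms of all fields and weight functions in $B_R(v)$. The term of a
good $v$ is $O(Z_v)$, the remainder is $O(\sum_{v\ {\rm bad}}Z_v)$, and
$\E Z_v^2=O(1)$. The Cauchy--Schwarz inequality and local convergence give
\begin{equation}\label{step3}
\limsup_{n\to\infty}\frac1n\,\E\big[W-|V_1|\,\E\zeta\big]
\leq\eps\,\E\big[W_\wurz-|B_R(\wurz)|\,\E\zeta\big]+O(\eps^{3/2}),
\end{equation}
where $W_\wurz$ is the corresponding maximum on the ball $B_R(\wurz)$ of $\T$.

We may take the fields and messages at the boundary of this ball from the RTP.
Let $\zeta_\ibf$ be the value of $\zeta$ at the variable $\ibf$. Maximizing
from the leaves to the root gives
\[
W_\wurz=\sum_{\ibf\in B_R(\wurz)}\zeta_\ibf
+\max_{s\in A}\Big\{X_\wurz(s)+\beta1\big\{s\neq\tau^\mu_R(B_R(\wurz))\big\}\Big\}.
\]
Given $\Fi_r$, each $\zeta_\ibf$ at depth $r$ has mean $\E\zeta$, so the sum
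has mean $\E|B_R(\wurz)|\,\E\zeta$. The last term has mean at most
$\beta\,\delta(R,\beta)$. Together with (\ref{step2}) and (\ref{step3}), this
proves (\ref{bonus}).
\end{proof}

\subsection{Stable optima}

\begin{proof}[Proof of Proposition~\ref{P:stab}]
All limits in $n$ are along the given subsequence, and we write $H=H_n$ and
$H^\eps=H^\eps_n$. Modulo constants, $x_v(H)$ is the sum of $g_v$ and the
max-marginal of $H-g_v(\sigma_v)$ at $v$. The latter is tight and independent
of $g_v$. Applying Lemma~\ref{L:spin} on the event that $g_1$ is not resampled,
we get from (\ref{stable}) that
\begin{equation}\label{xstable}
\lim_{\eps\downarrow0}\limsup_{n\to\infty}
\E\big[\|x_1(H)-x_1(H^\eps)\|\wedge1\big]=0.
\end{equation}

\emph{Step 1: joint max-marginals are additive.} Fix spins $s_1,\ldots,s_m$ and
put $D_m:=\max\{H(\sigma):\sigma_v=s_v\mbox{ for all }v\leq m\}-\max H$. We
claim that
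\begin{equation}\label{additive}
D_m-\sum_{v=1}^mx_v(H)(s_v)\longrightarrow0\quad\mbox{in probability.}
\end{equation}
With $1-\eps=e^{-t}$, resampling defines a reversible Markov semigroup $P_t$.
We have $\P[\sigma^*_1=\sigma^\eps_1]=\sum_s\E[f_s\,P_tf_s]$ with
$f_s:=1\{\sigma^*_1=s\}$, which is nonincreasing in $t$. Hence (\ref{stable})
implies $\E\dist(\sigma^*,\sigma^{1/n})\to0$.

For $\eps=1/n$, consider the event that exactly $m-1$ fields are resampled and
nothing else changes. Its conditional probability given the instance is bounded
away from zero as long as there are at most $2\alpha n$ clauses. Let $\hat H$
be $H$ with the fields at $1,\ldots,m-1$ resampled. By symmetry, it follows
that the maximizers of $H$ and $\hat H$ agree at $m$ with probability tending
to one. By Lemma~\ref{L:spin}, $x_m(\hat H)-x_m(H)\to0$ in probability.

Fix $C>0$ and suppose that the clauses that meet $\{1,\ldots,m-1\}$ have total
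norm at most $C$. With a fixed positive probability, independently of $H$, each
new field $\hat g_v$ prefers $s_v$ to all other spins by more than $2C$. On
this event the spins $s_1,\ldots,s_{m-1}$ are forced, whatever the spin at $m$,
so $x_m(\hat H)(s_m)=D_m-D_{m-1}$. The right-hand side depends only on $H$, and
$C$ is arbitrary. So $D_m-D_{m-1}-x_m(H)(s_m)\to0$ in probability, and
(\ref{additive}) follows by induction.

\emph{Step 2: the local limit.} Fix $0<\eps<1$ and $R\geq1$. Let $\pi_n$ be the
empirical measure of the pairs $(x_v(H),x_v(H^\eps))$. Along a further
subsequence, $\pi_n$ converges in law to some $\pi$, whose first marginal we
may take to be $\mu$.

Superpose the two instances. The common, deleted and added clauses form
independent Poisson processes. Let $B$ be the ball of radius $R$ around the
variable $1$ in the superposition, with the kinds of the clauses and both
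versions of the fields recorded. It converges to the ball of a Galton--Watson
tree. The empirical distribution of these balls has a deterministic limit, so
by exchangeability $B$ and $\pi_n$ are asymptotically independent.

Remove the interior of $B$, and all clauses that meet it, from both instances.
Call the results $H_-$ and $H^\eps_-$, and let $\pi^-_n$ be their empirical
measure of pairs of max-marginals. Given $B$ and its labels, this pair of
instances is exchangeable. Its law is that of $(H,H^\eps)$ on the remaining
variables, conditioned on the interior variables being isolated. For an
interior of bounded size, this event has probability bounded away from zero.
So (\ref{additive}) holds for $H_-$ and $H^\eps_-$ at the boundary variables of
$B$ together with one more uniformly chosen variable $w$.

The removed terms interact with $H_-$ only through the boundary of $B$. This
has two consequences, up to errors that tend to zero in probability. First,
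$x_w(H)=x_w(H_-)$, and likewise for $H^\eps$, so $\pi^-_n$ can be replaced by
$\pi_n$. Second, maximizing $H$ over the spins outside $B$ leaves, up to a
constant, the removed terms plus $\sum_vx_v(H_-)(\sigma_v)$, where $v$ runs
over the boundary. The same holds for $H^\eps$.

Given $B$ and $\pi^-_n$, the pairs $(x_v(H_-),x_v(H^\eps_-))$ on the boundary
are a sample without replacement from $\pi^-_n$. We conclude that
$(\pi_n,x_1(H),x_1(H^\eps))$ converges in law to $(\pi,X,X')$, constructed as
follows. Take the limiting ball independently of $\pi$, and put i.i.d.\ pairs
with law $\pi$ on its boundary. Compute $X$ by (\ref{gamma}) from the first
coordinates and the original fields and clauses. Compute $X'$ from the second
coordinates and the resampled fields and clauses.

Given $\pi$, the law of $X$ is $T^R(\mu)$. It is also $\mu$, since given
$\pi_n$, the law of $x_1(H)$ is $\mu_n$. Taking $R=1$ shows that $T(\mu)=\mu$
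a.s. Still with $R=1$, the restriction of $\sigma^*$ to $B_1(1)$ converges,
jointly with the ball, to the unique maximizer of the star problem
(\ref{star}). By (\ref{pervar}) and Lemma~\ref{L:star}, we get
$\E M_n/n\to\E\,\Bi(\mu)$. This limit does not depend on the further
subsequence.

\emph{Step 3: endogeny.} Let $f:S\to[-1,1]$ be Lipschitz. For a solution $\mu$,
let $v_R(\mu):=\E\Var(f(X_\wurz)\,|\,\Fi_R)$, computed in its RTP. In the limit
of Step~2, condition on $\pi$ and on the ball of radius $R$ of the original
instance. Let $Z$ be the family of i.i.d.\ pairs on the boundary of this ball.
Let $D$ be all remaining randomness: which clauses are deleted, the resampled
fields, and the added subtrees with their boundary values. Then $Z$ and $D$ are
independent, $f(X)$ is a function of $Z$, and $f(X')=G(Z,D)$ for some $G$.

Put $\ov G:=\E_DG(\,\cdot\,,D)$ and take Hoeffding decompositions in $Z$. Let
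$I$ be nonempty and fix a boundary variable in $I$. The component
$G(\,\cdot\,,D)_I$ vanishes unless none of the $R$ clauses between this
variable and the root is deleted. By the Cauchy--Schwarz inequality,
\[
\|\ov G_I\|_2^2\leq(1-\eps)^R\,\E_D\|G(\,\cdot\,,D)_I\|_2^2.
\]
Summing over $I$ gives $\Var\ov G\leq(1-\eps)^R$. By Jensen's inequality,
$\|f(X)-\ov G\|_2\leq\|f(X)-f(X')\|_2$. Removing the conditioning, we find that
\[
\big(\E\,v_\infty(\mu)\big)^{1/2}\leq\big(\E\,v_R(\mu)\big)^{1/2}
\leq\limsup_{n\to\infty}\big\|f(x_1(H))-f(x_1(H^\eps))\big\|_2+(1-\eps)^{R/2}.
\]
Let $R\to\infty$ and then $\eps\downarrow0$. By (\ref{xstable}),
$v_\infty(\mu)=0$ a.s. Applying this to countably many $f$ that separate points
shows that $\mu$ is a.s.\ endogenous.
\end{proof}

\subsection{Two-valued spins}

\begin{proof}[Proof of Theorem~\ref{T:AT}]
The second claim follows from the first and Theorem~\ref{T:main}. If $F$ is
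a.s.\ constant, then messages a.s.\ do not depend on their inputs, so $\mu$ is
endogenous and $K=0$. We exclude this case.

Let $q$ be the density of $\mu$, which is a.e.\ positive. By (\ref{kinks}),
$K\phi(s)=\int q(x-s)\psi(x)\,\di x$ for a function $\psi$ with
$\|\psi\|\leq d(k-1)\|\phi\|$, and $\psi\geq0$ if $\phi\geq0$. Translation is
continuous in $L^1$, so $K$ is compact. For $\phi\geq0$, the function $K\phi$
is either zero or strictly positive. In particular $K1>0$, so
$\lambda:=\lambda(\mu)>0$. The Krein--Rutman theorem gives a nonzero
$\phi\geq0$ with $K\phi=\lambda\phi$, and this $\phi$ is strictly positive.

We view the RTP as a recursion for messages. The message $V$ of a clause is a
function of local disorder and of the messages $V_i$ of the next generation of
clauses. The local disorder consists of the weight function of the clause and
the fields and clause numbers of its children. The number of $V_i$ is Poisson
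with mean $d(k-1)$, and an added message $s$ produces the output $F(s)$. For
$0\leq R\leq\infty$, let $\E_R$ refer to two copies $V,V'$ that are
conditionally independent given $R$ generations of local disorder. Then $\mu$
is endogenous if and only if $\E_\infty|V-V'|=0$, and in that case
$\E_R|V-V'|\to0$. Let $[V,V']$ be the interval with endpoints $V$ and $V'$.

\emph{Nonendogeny implies $\lambda>1$.} Let $\Phi$ be a primitive of $\phi$, so
that $a:=\E_\infty|\Phi(V)-\Phi(V')|>0$. Change the inputs from $V_i$ to $V'_i$
one at a time, child by child. Since $F$ is monotone, the triangle inequality
and Mecke's formula give
\begin{equation}\label{sub}
a\leq d(k-1)\,\E_\infty\big|\Phi(F(V))-\Phi(F(V'))\big|
=\E_\infty\int_{[V,V']}K\phi(s)\,\di s=\lambda a.
\end{equation}
With positive probability, the first child has exactly two clauses, with
$V_1<V'_1$ and $V_2>V'_2$, and its field $g$ is such that $g+V'_1+V_2$ lies
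strictly between $c_1$ and $c_2$. The first two increments are then nonzero and
have opposite signs. So the inequality in (\ref{sub}) is strict, and
$\lambda>1$.

\emph{Endogeny implies $\lambda\leq1$.} Suppose that $\mu$ is endogenous and
$\lambda>1$. We first note that $\E_R|V-V'|>0$ for each finite $R$. For $R=0$
this holds because $F(0)$ is not deterministic. If $\E_{R+1}|V-V'|=0$, then
conditionally resampling a single input does not change the output. By Mecke's
formula, this gives $\E_R\int_{[V,V']}K1=0$, and hence $\E_R|V-V'|=0$.

For $\delta>0$ and $z\in\R$, let $f_z$ be a primitive of
$\sqrt\phi\,1_{[z,z+\delta]}$ on $[-L,L]$. Put
$\chi(s,t):=\sqrt{\phi(s)\phi(t)}\,(\delta-|s-t|)^+$ and
\[
a_R:=\int\E_R\big(f_z(V)-f_z(V')\big)^2\,\di z
=\E_R\iint_{[V,V']^2}\chi(s,t)\,\di s\,\di t.
\]
For fixed $\delta$, this is bounded above and below by constant multiples of
$\E_R|V-V'|^2$. So $a_R>0$ and $a_R\to0$.

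Given $R+1$ generations of disorder, the inputs $V_i$ are independent. Keeping
only the Hoeffding components of order one gives
$\E_{R+1}(f_z(V)-f_z(V'))^2\geq\E\sum_iD_iD'_i$. Here $D_i$ and $D'_i$ are the
increments of $f_z(V)$ when $V_i$ is changed to $V'_i$, with all other inputs
unprimed and primed, respectively. By Mecke's formula,
\begin{equation}\label{bessel}
a_{R+1}\geq\E_R\iint_{[V,V']^2}\chi_R(s,t)\,\di s\,\di t,
\end{equation}
where
\[
\chi_R(s,t):=d(k-1)\,\E\big[\dot F(s)\dot F_R(t)\,\chi(F(s),F_R(t))\big].
\]
The function $F_R$ is a copy of $F$ with the same weight function, and by
endogeny the differences between their inputs tend to zero in probability. The
kinks $c_1-X_2$ and $c_2-X_2$ of $F$ have atomless laws, so (\ref{kinks}) shows
that $\sup_t\P[\dot F_R(t)\neq\dot F(t)]\to0$. Hence $\chi_R$ converges
uniformly to the kernel $\chi_\infty$ in which $F_R$ is replaced by $F$.

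Since $F$ is monotone, $\dot F(s)\dot F(t)\geq0$. If both derivatives are
nonzero, then $|F(s)-F(t)|=|s-t|$. Therefore
\[
\chi_\infty(s,t)=(\delta-|s-t|)^+\cdot d(k-1)\,
\E\Big[\dot F(s)\dot F(t)\sqrt{\phi(F(s))\phi(F(t))}\Big].
\]
As $|s-t|\to0$, the factor after the dot tends to $K\phi(s)=\lambda\phi(s)$,
uniformly in $s$. For small $\delta$, we thus have
$\chi_\infty\geq\lambda'\chi$ for some $\lambda'>1$. Now (\ref{bessel}) gives
\[
a_{R+1}\geq\lambda'a_R-o(1)\,\E_R|V-V'|^2\geq a_R
\]
for all large $R$. This contradicts $0<a_R\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:VB}]
Here $L=1$, and $F(s)$ is $J$ times the truncation of $X_2+s$ to $[-1,1]$. Any
solution $\mu$ is the law of the sum of $h$ and a Poisson$(d)$ number of
independent symmetric terms bounded by one. So its density $q$ is even and at
most $(2\pi v)^{-1/2}$. Hence $\lambda(\mu)\leq\|K1\|\leq2d(2\pi v)^{-1/2}$,
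which is at most one if $v\geq2d^2/\pi$.

Put $w:=v+d$. Since $1-\cos x\leq x^2/2$, the characteristic function of $\mu$
is at least $e^{-wt^2/2}$. On even functions, $K$ acts as the symmetric
integral operator on $[-1,1]$ with kernel $d\,q(t-s)$. We bound its spectral
radius by the Rayleigh quotient of the constant function, and use Plancherel's
theorem and Jensen's inequality:
\[
\lambda(\mu)\geq\frac d2\iint_{[-1,1]^2}q(t-s)\,\di s\,\di t
\geq\frac d2\iint_{[-1,1]^2}\frac{e^{-(t-s)^2/(2w)}}{\sqrt{2\pi w}}\,\di s\,\di t
\geq\frac{2d\,e^{-1/(3w)}}{\sqrt{2\pi w}}.
\]
If $0<v<2d^2/\pi-d-1$, then $w>1$, so $we^{2/(3w)}\leq w+1<2d^2/\pi$. This
gives $\lambda(\mu)>1$ for every solution. Both claims now follow from
Theorems~\ref{T:main} and \ref{T:AT}.
\end{proof}

\appendix

\section{The concavity condition}\label{A:conc}

We first check (C) for the examples of Section~\ref{S:model}. Let
$\theta=-J1_E$, where $E\subset A^k$ is a random forbidden set and $J\geq0$ is
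an independent penalty. With $e^*:=\max_re_r$, one has
\[
\max_r\big\{e_r-J1_E(s^r)\big\}
=e^*-\int_0^J1\big\{s^r\in E\mbox{ for all $r$ with }e_r\geq e^*-t\big\}\,\di t.
\]
So (C) holds if for each $\ell$, the probability $P(\nu)$ that
$s^1,\ldots,s^\ell$ all lie in $E$ is a convex function of
$\nu\in\Pc(A^\ell)$. This is the case in the following examples.
\begin{enumerate}
\item For Max-$k$-SAT, $E$ is a uniformly chosen point of $\{-1,1\}^k$, and
$P(\nu)=2^{-k}\big(\nu(1,\ldots,1)+\nu(-1,\ldots,-1)\big)^k$.
\item For Max-$q$-Cut and hypergraph coloring, $E$ is the set of constant
tuples, and $P(\nu)=\sum_{s\in A^\ell}\nu(s)^k$.
\item For independent sets with a finite penalty, $A=\{0,1\}$ and
$E=\{(1,\ldots,1)\}$, and $P(\nu)=\nu(1,\ldots,1)^k$.
\item For the $k$-spin glass with symmetric couplings and even $k$, the weight
function has the above form up to an additive constant, where
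$E=\{s:s_1\cdots s_k=\iota\}$ for a uniform sign $\iota$. Then
$P(\nu)=2^{-\ell}\sum_I\big(\int\prod_{r\in I}s^r\,\nu(\di s)\big)^k$, where
$I$ runs over the subsets of $\{1,\ldots,\ell\}$ of even size.
\end{enumerate}

The rest of this appendix adapts the argument of \cite{FL03,PT04} to zero
temperature and general $A$.

\begin{lemma}[General inputs]\label{L:soft}
Assume {\rm(C)}. If $\theta$ is replaced by its extension (\ref{ext}), then
(\ref{conc}) is a concave function of $\nu\in\Pc(\ov S^\ell)$.
\end{lemma}

\begin{proof}
By continuity, it suffices to consider measures on a finite set
$\mathcal X\subset\ov S^\ell$. Take $m$ auxiliary variables $w$ for each point
of $\mathcal X$, and write $x_w$ for the point to which $w$ belongs. To each
$r\leq\ell$ and each assignment $\tau$ of spins to the auxiliary variables,
give the energy $e_{r,\tau}:=e_r+\sum_wx^r_w(\tau_w)$, and discard the pairs of
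energy $-\infty$. For distinct $w_1,\ldots,w_k$,
\[
\max_{r,\tau}\big\{e_{r,\tau}+\theta(\tau_{w_1},\ldots,\tau_{w_k})\big\}
=\max_r\big\{e_r+\theta[x^r_{w_1},\ldots,x^r_{w_k}]\big\}.
\]
Choose a point of $\mathcal X$ according to $\nu$, and then one of its $m$
variables $w$ uniformly. The law of the vector $(\tau_w)_{(r,\tau)}$ is affine
in $\nu$. Independent choices $w_1,\ldots,w_k$ are distinct with probability
$1-O(1/m)$. Apply (C) with the index set of pairs $(r,\tau)$ and let
$m\to\infty$.
\end{proof}

\begin{lemma}[Interpolation]\label{L:interp}
Assume {\rm(C)}. Let $I$ be a finite set, let $H:A^n\times I\to\R$, let $V$ be
a nonempty set of variables, and let $m\geq0$. Let $\mathbf x=(x^i)_{i\in I}$
be a random element of $S^I$. For $0\leq t\leq1$, add to $H(\sigma,i)$
independent Poisson numbers of terms of the forms
\[
\theta(\sigma_{v_1},\ldots,\sigma_{v_k}),\qquad
\theta[\sigma_{v_1},x^i_2,\ldots,x^i_k],\qquad
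\theta[x^i_1,\ldots,x^i_k],
\]
with means $tm$, $(1-t)km$ and $t(k-1)m$, respectively. Each term uses its own
copy of $\theta$, independent uniform $v_j\in V$, and independent copies
$\mathbf x_j$ of $\mathbf x$. Then the expected maximum $\varphi(t)$ over
$(\sigma,i)$ satisfies $\varphi(1)\leq\varphi(0)$.
\end{lemma}

\begin{proof}
Let $r$ run over the pairs $(\sigma,i)$ and let $e_r$ be the value of the
function at time $t$. Let $G$ be the symmetric $k$-linear form obtained by
using $k$ different measures in the extension of (\ref{conc}). Let $\nu$ be the
law of $(\sigma_v)_{(\sigma,i)}$ for a uniform $v\in V$, and let $\nu'$ be the
law of $(x^i)_{(\sigma,i)}$. Differentiating the Poisson means gives
\[
\dot\varphi(t)=m\,\E\big[G(\nu,\ldots,\nu)-kG(\nu,\nu',\ldots,\nu')
+(k-1)G(\nu',\ldots,\nu')\big].
\]
By Lemma~\ref{L:soft}, $G(\nu,\ldots,\nu)$ lies below its tangent at $\nu'$, so
$\dot\varphi\leq0$.
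\end{proof}

\begin{proof}[Proof of formula (\ref{upper})]
Let $w_1>w_2>\cdots$ be a Poisson process on $\R$ with intensity
$ye^{-yw}\,\di w$. Shifting its points by bounded i.i.d.\ amounts $Y_i$ has, in
law, the same effect as a translation by $y^{-1}\log\E e^{yY_1}$. Therefore
\begin{equation}\label{shift}
\E\max_i(w_i+Y_i)=\E w_1+y^{-1}\log\E e^{yY_1}.
\end{equation}
Apply Lemma~\ref{L:interp} with $I=\{1,\ldots,\ell\}$, $V=\{1,\ldots,n\}$,
$m=\alpha n$ and $H(\sigma,i)=w_i+\sum_vg_v(\sigma_v)$. For $\mathbf x$, draw
a measure $\xi$ with law $\rho$ and let the $x^i$ be i.i.d.\ with law $\xi$.
Average over the $w_i$ and $g_v$, and let $\ell\to\infty$ by monotone
convergence. Conditionally on the fields, weight functions, Poisson numbers,
chosen variables and measures $\xi$, we can use (\ref{shift}). This gives
\begin{align*}
\varphi(0)&=\E w_1+ny^{-1}\,\E\log\big\langle e^{y\zeta[\omega](x)}\big\rangle,\\
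\varphi(1)&=\E w_1+\E M_n
+\alpha(k-1)ny^{-1}\,\E\log\big\langle e^{y\theta[x_1,\ldots,x_k]}\big\rangle,
\end{align*}
and (\ref{upper}) follows.
\end{proof}

\section{Earlier work on the cavity method}\label{A:earlier}

For the random assignment problem, AEU was proved by Aldous \cite{Ald01} and
endogeny by Bandyopadhyay \cite{Ban11}. Cavity predictions and locality have
since been established for several other problems with continuous weights; see
\cite{GNS06,Was12,GGW14,KL26}. These works use the special structure of
matchings and related problems, or decay of correlations under arbitrary
boundary conditions. Endogeny only involves i.i.d.\ boundary conditions. By
Theorem~\ref{T:main}, this is enough in our setting, and nothing weaker will
do. The implication (i)$\Rightarrow$(ii) combines the scheme of \cite{AB05}
with the bounds of \cite{FL03,PT04} and needs no new idea. The implications
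(ii)$\Rightarrow$(i), (i)$\Rightarrow$(iii) and (iv)$\Rightarrow$(i) are, as
far as we know, new.

The hierarchical M\'ezard--Parisi formula has recently been proved for large
classes of diluted models \cite{Ope26,Pan26a}, including a zero temperature
version for $k$-SAT \cite{Pan26b}. It expresses the limit through a variational
problem over trial states of all depths. By itself, it does not say when the
replica symmetric level suffices, and we do not use it. At positive
temperature, the replica symmetric region was determined in \cite{CKPZ18} for
symmetric models whose cavity solution is constant. That solution is trivially
endogenous, and the prediction fails because of a condensation transition.
Theorem~\ref{T:main} shows that no such second obstruction exists at zero
temperature under (\ref{field}).

Several steps of our proofs have precedents. Toninelli \cite{Ton02} used a
trial state with one step of symmetry breaking to disprove the replica
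symmetric formula for the Sherrington--Kirkpatrick model beyond the de
Almeida--Thouless line. His trial state is a small perturbation in the
direction of an unstable mode, whereas Proposition~\ref{P:strict} involves no
linearization. The function $Q$ in its proof plays a role similar to the
potential functions of coding theory \cite{KYMP14}. That asymptotic
independence of spins leads to the cavity equations was shown at positive
temperature in \cite{CP16}, and Step~2 in the proof of
Proposition~\ref{P:stab} is a zero temperature analogue. The estimate in Step~3
of that proof is modeled on the revealment inequality of Schramm and Steif
\cite{SS10}. The easy implication (iii)$\Rightarrow$(iv) is Chatterjee's
observation that chaos produces multiple valleys \cite{Cha14}. Finally, Warren
\cite{War05} characterized endogeny on finite state spaces by a linearized
equation, under extra conditions in the critical case. The first claim of
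Theorem~\ref{T:AT} is a counterpart of his result for the RDE (\ref{RDE}).

\end{document}
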